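\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Sym}{\mathcal{S}}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Very weak solutions to the Monge--Amp\`ere equation in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an $h$-principle for the Monge--Amp\`ere equation $\Det\nabla^2v=f$ in every dimension $n\geq3$. Solutions of class $C^{1,\beta}$ are dense in $C^0$ for all $\beta<n/(n+2)$ if $n\geq4$, and for all $\beta<4/7$ if $n=3$. These exponents exceed the Onsager-type exponent $(n-1)/(n+1)$, which is the counterpart of the exponent $1/3$ in the plane. The proof is by convex integration with thin tubes that follow asymptotic directions of the approximate solution.
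\end{abstract}

\maketitle

\section{Introduction}

This paper is about the Monge--Amp\`ere equation in three or more variables, for functions that need not be convex or twice differentiable. For smooth functions on $\R^n$ one has the identity
\begin{equation}\label{e:identity}
\det\nabla^2(v+u)-\det\nabla^2v=\dv\dv\Q(v,u),\qquad \Q(v,u):=u\int_0^1\cof\nabla^2(v+tu)\,dt,
\end{equation}
because the cofactor matrix of a Hessian is divergence free. Two derivatives can therefore be moved to a test function, and the Hessian determinant extends continuously to $C^{1,\beta}$ for $\beta>1-\frac2n$. This is contained in the work of E.~Baer and D.~Jerison \cite{BJ}, and we recall it in Lemma \ref{l:det}. We denote the extension by $\Det\nabla^2v$ and call $v$ a \emph{very weak solution} on an open set $\Omega\subset\R^n$ if
\begin{equation}\label{e:MA}
\Det\nabla^2v=f\quad\text{in }\mathcal D'(\Omega).
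\end{equation}

For $n=2$, M.~Lewicka and M.~R.~Pakzad \cite{LP} discovered that \eqref{e:MA} is flexible. Adapting the construction of Nash \cite{Nash} in the form given in \cite{CDS}, they showed that $C^{1,\beta}$ solutions are dense in $C^0$ for $\beta<1/7$. They also proved rigidity for $\beta>2/3$. The flexible range was extended to $\beta<1/5$ by W.~Cao and L.~Sz\'ekelyhidi \cite{CS}, and to $\beta<1/3$ by W.~Cao, J.~Hirsch and D.~Inauen \cite{CHI}. In higher dimensions the method has been applied to the Monge--Amp\`ere \emph{system} \cite{L,CHIL} and to quadratic Hessian equations \cite{DM}. All of these problems are quadratic in $\nabla v$ once they are written in weak form. The determinant in dimension $n\geq3$ is not, and to our knowledge no density theorem for \eqref{e:MA} was known in that case.

The basic question in this subject is how much regularity is needed before a weak solution behaves like a classical one. For \eqref{e:MA} there are two natural exponents. Above $\frac n{n+1}$ the equation controls the degree of $\nabla v$. For positive $f$ this gives Alexandrov's maximum principle, which rules out density (Lemma \ref{l:rigid}). The second exponent is $\frac{n-1}{n+1}$, which is critical for the energy $\int v\det\nabla^2v$, an expression with $n+1$ factors and $2n$ derivatives. It is analogous to Onsager's exponent for the Euler equations \cite{Isett}, and for $n=2$ it is the exponent $1/3$ of \cite{CHI}. For the related problem of isometric embeddings, Gromov \cite{Gromov} has suggested that the true threshold is $1/2$, so that flexibility would persist beyond the Onsager exponent.

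We show that \eqref{e:MA} is flexible beyond the Onsager exponent in every dimension $n\geq3$. Set
$$
\beta_3=\frac47,\qquad\qquad \beta_n=\frac n{n+2}\quad\text{for }n\geq4 .
$$

\begin{theorem}\label{t:main}
Let $n\geq3$, let $\Omega\subset\R^n$ be open and bounded, and let $1-\frac2n<\beta<\beta_n$. Assume that $f\in L^p(\Omega)$ with $p>\frac1{1-\beta}$, or more generally that
$$
f=\dv\dv F,\qquad F\in C^{0,\kappa}(\bar\Omega,\R^{n\times n}_{\rm sym}),\qquad 2-n(1-\beta)<\kappa\leq1 .
$$
Then for every $v^\flat\in C^0(\bar\Omega)$ and every $\eps>0$ there is a solution $v\in C^{1,\beta}(\bar\Omega)$ of \eqref{e:MA} with
$$
\|v-v^\flat\|_{C^0(\bar\Omega)}\leq\eps .
$$
If $v^\flat\in C^\infty(\bar\Omega)$ and $0<\alpha<1-\frac2n$, then one can also achieve $\|v-v^\flat\|_{C^{1,\alpha}(\bar\Omega)}\leq\eps$.
\end{theorem}

In particular the approximation holds in $C^1$, which is impossible in the plane. By Lemma \ref{l:det}, neither the bound on $\alpha$ nor the bound on $\kappa$ can be improved, except possibly at the endpoint. The theorem should also be compared with the result of Urbas \cite{Urbas} that a \emph{convex} solution of $\det\nabla^2v=1$ is smooth as soon as it lies in $C^{1,\beta}$ for some $\beta>1-\frac2n$. Without convexity, solutions of the same equation with the same regularity are dense.

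In the proof we write the error of an approximate solution as $\dv\dv R$. A perturbation with Hessian of size $M$, supported in thin tubes parallel to a vector $e$, absorbs an error $R=\rho\,e\otimes e$ of either sign. These tubes are modelled on the Mikado flows of Daneri and Sz\'ekelyhidi \cite{DS}. Oscillations in $n-1$ variables also appear in the counterexamples of \cite{BJ}. The main new error has size $|\rho\,\partial_e^2v|/M$, and this term alone would limit the scheme to the exponent $\frac{n-1}{n+1}$. We remove it by placing the tubes along \emph{asymptotic directions}, for which $\partial_e^2v=0$. This requires that $R:\nabla^2v=0$ and that $\nabla^2v$ be indefinite wherever $R\neq0$. Section \ref{s:decomp} shows that both conditions can be arranged up to a small remainder, even when $v$ is convex to begin with. As in the diagonalisation of \cite{CS} and the integration by parts of \cite{CHI2}, we make constant use of the kernel of the linear operator acting on $R$.

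Finally, we mention what remains open. We do not determine the threshold, which lies between $\beta_n$ and $\frac n{n+1}$, and we do not prescribe boundary values. The expression $\frac n{n+2}$ equals $1/2$ for $n=2$, but our proof needs a third dimension and gives nothing in the plane.

\section{Preliminaries}\label{s:prelim}

Throughout, $n\geq3$. We write $\|\cdot\|_0$, $\|\cdot\|_1$ and $\|\cdot\|_{1+\beta}$ for the norms of $C^0$, $C^1$ and $C^{1,\beta}$ on $\R^n$. Function spaces on $\bar\Omega$ consist of restrictions of functions on $\R^n$. The space of symmetric matrices is $\Sym$, with inner product $X:Y$ and norm $|X|$. We set $a\odot b=\frac12(a\otimes b+b\otimes a)$ and $H(a,b)=Ha\cdot b$.

We write $g=O_r(a)$ if
$$
\|\nabla^jg\|_0\leq C_j\,a\,r^{-j}\quad\text{for every }j\geq0 .
$$
Thus $O_r(a)O_r(b)=O_r(ab)$, and $O_r(a)$ implies $O_{r'}(a)$ for $r'\leq Cr$. In statements that use this notation, all constants depend only on $n$ and on the constants in the hypotheses.

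A \emph{stress} is a smooth map $R:\R^n\to\Sym$, and $R\sim R'$ means that $\dv\dv(R-R')=0$. A \emph{pair} $(v,R)$ consists of a smooth function and a stress. We write $(v,R)\sim(v',R')$ if
$$
\det\nabla^2v+\dv\dv R=\det\nabla^2v'+\dv\dv R' .
$$
By \eqref{e:identity}, for every smooth $u$,
\begin{equation}\label{e:move}
(v,R)\sim\big(v+u,\;R-\Q(v,u)\big).
\end{equation}

Below, $g_\ell=g*\varphi_\ell$ denotes mollification at scale $\ell$ with an even kernel $\varphi\in C_c^\infty(\R^n)$ of integral one.

\begin{lemma}\label{l:det}
Let $1-\frac2n<\beta<1$ and $\kappa(\beta)=2-n(1-\beta)$. If $v\in C^{1,\beta}(\R^n)$, then $\det\nabla^2v_\ell$ converges to a distribution $\Det\nabla^2v$ as $\ell\to0$, and for $\ell\le1$
\begin{equation}\label{e:det}
\Det\nabla^2v=\det\nabla^2v_\ell+\dv\dv R^\ell,\qquad\|R^\ell\|_0\leq C\|v\|_{1+\beta}^n\,\ell^{\kappa(\beta)} .
\end{equation}
The map $v\mapsto\Det\nabla^2v$ is continuous from $C^{1,\beta}$ to $\mathcal D'$. If $\kappa(\beta)<1$, then $\Det\nabla^2v=\dv\dv F$ for some $F\in C^{0,\kappa(\beta)}$.
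\end{lemma}

\begin{proof}
Let $\|v\|_{1+\beta}=1$ and $\ell/2\leq\ell'\leq\ell$. Then $v_{\ell'}-v_\ell=O_\ell(\ell^{1+\beta})$ and $\nabla^2v_\ell=O_\ell(\ell^{\beta-1})$, so that $\Q(v_\ell,v_{\ell'}-v_\ell)=O_\ell(\ell^{\kappa(\beta)})$. Summing \eqref{e:identity} over dyadic scales gives the convergence, the estimate \eqref{e:det} and the last assertion. Continuity follows from \eqref{e:det}, since $\det\nabla^2v_\ell$ depends continuously on $v$ for fixed $\ell$.
\end{proof}

The definition is local, and for smooth $v$ it gives the usual determinant. The next lemma is not needed for Theorem \ref{t:main}, but shows that the theorem fails for $\beta>\frac n{n+1}$. The argument is a known one; see \cite{CDS,LP} for $n=2$ and \cite{GO} for general Jacobians.

\begin{lemma}\label{l:rigid}
Let $\frac n{n+1}<\beta<1$ and let $v\in C^{1,\beta}(\bar\Omega)$ solve \eqref{e:MA} with $f$ continuous and positive. Then for every ball $B=B_r(x_0)\Subset\Omega$,
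$$
\min_{\partial B}v-v(x_0)\leq C(n)\,r\Big(\int_Bf\Big)^{1/n}.
$$
\end{lemma}

\begin{proof}
Let $\phi\in C_c^\infty(\R^n\setminus\nabla v(\partial B))$. For small $\ell$ we may test \eqref{e:det} with $\mathbf 1_B\,\phi(\nabla v_\ell)$, whose second derivatives are at most $C\ell^{\beta-2}$. Since $\kappa(\beta)+\beta-2>0$, letting $\ell\to0$ gives
$$
\int_B\phi(\nabla v)f\,dx=\int\phi(p)\deg(\nabla v,B,p)\,dp .
$$
So the degree is nonnegative, and it is at least one on $\nabla v(B)\setminus\nabla v(\partial B)$. The set $\nabla v(\partial B)$ is null because $n\beta>n-1$. Hence $|\nabla v(B)|\leq\int_Bf$. Finally, $\nabla v(B)$ contains every $p$ with $r|p|<\min_{\partial B}v-v(x_0)$.
\end{proof}

We also need a right inverse of the divergence that preserves supports.

\begin{lemma}\label{l:div}
Let $Q\subset\R^d$ be an open cube of side $r$. There is a linear operator $\mathcal B$ from $\{g\in C_c^\infty(Q):\int g=0\}$ to $C_c^\infty(Q,\R^d)$, commuting with differentiation in parameters, such that
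$$
\dv\mathcal Bg=g,\qquad\|\nabla^j\mathcal Bg\|_0\leq C_j\,r\max_{i\leq j}r^{i-j}\|\nabla^ig\|_0 .
$$
If moreover $\int xg\,dx=0$, then $\int\mathcal Bg=0$, so that $\mathcal B$ can be applied again to each component.
\end{lemma}

\begin{proof}
By scaling let $Q=(0,1)^d$. Fix $\eta\in C_c^\infty(0,1)$ with integral one, and put $g_0=g$ and $g_i=\eta(x_1)\cdots\eta(x_i)\int g\,dx_1\cdots dx_i$. Then $g_d=0$, and we let $(\mathcal Bg)_i$ be the primitive of $g_{i-1}-g_i$ in the variable $x_i$. The last assertion follows from $\int\mathcal Bg=-\int xg\,dx$.
\end{proof}

The profiles of our perturbations come from the following lemma. For $U\in C_c^\infty(\R^d)$ set
$$
E(U)=\int U\det\nabla^2U,\qquad L(U)=\int U\cof\nabla^2U .
$$

\begin{lemma}\label{l:profile}
Let $d\geq2$. Then $E$ takes both signs. Moreover, there are even functions $U_\pm\in C_c^\infty((-1,1)^d)$ with disjoint supports such that
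$$
E(U_\pm)=\pm(d+1),\qquad L(U_+)=L(U_-).
$$
\end{lemma}

\begin{proof}
Let $0\le A\in C_c^\infty(1,2)$ be a bump that rises much more steeply than it falls. If $d$ is even and $U=A(|x|)$, then $E(U)=-c\int(A')^{d+1}<0$ with $c>0$, and $E(-U)=-E(U)$.

If $d$ is odd, take $U(y,s)=V(y)B(s)$ with $V=A(|y|)$ on $\R^{d-1}$ and a bump $B\geq0$. Then
$$
\det\nabla^2U=B^{d-1}B''\,V\det\nabla^2V-B^{d-2}(B')^2\,(\cof\nabla^2V)(\nabla V,\nabla V),
$$
and integration by parts gives
$$
E(U)=-\frac{d+1}2\int B^{d-1}(B')^2\int V^2\det\nabla^2V=c\int A\,(A')^d>0,\qquad c>0 .
$$
Replacing $A(r)$ by $A(3-r)$ reverses the sign.

Both $E$ and $L$ are additive over disjoint supports, and invariant under translations and under $x\mapsto-x$. They are homogeneous of degrees $d+1$ and $d$ respectively, and dilations preserve the sign of $E$. Choose $V_\pm$ with small support and $\pm E(V_\pm)>0$. Write $[V]_z=V(\cdot-z)+V(-\cdot-z)$, and choose points $z_1,\dots,z_4$ such that all the bumps below have disjoint supports in the cube. For $d$ even take $U_+=[V_+]_{z_1}$ and $U_-=-[V_+]_{z_2}$, and normalise by a common factor. For $d$ odd take positive multiples of $[V_+]_{z_1}-[V_+]_{z_2}$ and $[V_-]_{z_3}-[V_-]_{z_4}$; then $L(U_\pm)=0$.
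\end{proof}

\section{Decomposition}\label{s:decomp}

In this section we rewrite an arbitrary stress in terms of asymptotic directions. We first make it pointwise orthogonal to the Hessian.

\begin{proposition}\label{p:orth}
Let $(v,R)$ be a pair with $\nabla^2v=O_1(1)$ and $R=O_1(1)$. Then there is a pair $(v_1,R_1)\sim(v,R)$ with $v_1-v=O_1(1)$ and $R_1=O_1(1)$, such that
$$
R_1:\nabla^2v_1=0
$$
and $\nabla^2v_1$ has at every point at least two eigenvalues of modulus at least $1$.
\end{proposition}

\begin{proof}
\textbf{Step 1. A periodic function with Hessian of rank at least two.} Let
$$
W(x)=e^{\cos x_2}\cos x_3+e^{\sin x_2}\cos x_1 .
$$
Suppose that $\nabla^2W$ has rank at most one at some point. Since $W_{13}=0$, we have $W_{11}W_{33}=0$ there. If $W_{33}=0$, then also $W_{23}=0$. This means $\cos x_3=\sin x_2=0$, and then $W_{11}W_{22}-W_{12}^2=-1$. If $W_{11}=0$, we find in the same way $\cos x_1=\cos x_2=0$ and $W_{22}W_{33}-W_{23}^2=-1$. Both cases are impossible. By periodicity, $\nabla^2W$ has everywhere two eigenvalues of modulus at least some $c>0$.

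\textbf{Step 2. Removing the local averages of $R:\nabla^2v$.} Let $\chi_k=\chi(\cdot-k)$, $k\in\Z^n$, be a partition of unity with $0\leq\chi\in C_c^\infty((-1,1)^n)$ and $\chi=1$ on $B_{1/4}$. By Lemma \ref{l:profile} there are $V_\pm\in C_c^\infty(B_{1/4})$ with $E(V_\pm)=\pm1$. Put $V^t=tV_+$ for $t\geq0$ and $V^t=|t|V_-$ for $t\leq0$. For real parameters $t_k$ define
$$
\bar u=\sum_kV^{t_k}(\cdot-k),\qquad\bar v=v+\bar u,\qquad\bar R=R-\Q(v,\bar u).
$$
The integral $\bar I_k=\int\chi_k\bar R:\nabla^2\bar v$ depends only on $t_k$, and its leading term is $-E(V^{t_k})$. More precisely,
$$
\big|\bar I_k+|t_k|^nt_k\big|\leq C(1+|t_k|^n).
$$
Hence there is a constant $T$ such that $\bar I_k\leq-2$ for $t_k=T$ and $\bar I_k\geq2$ for $t_k=-T$. From now on $|t_k|\leq T$, so that $\bar u$ and $\bar R$ are $O_1(1)$. Define
$$
\hat u=A\nu^{-2}W(\nu x),\qquad v_1=\bar v+\hat u,\qquad\hat R=\bar R-\Q(\bar v,\hat u).
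$$
By Step 1 we can fix $A$ so large that the condition on the eigenvalues holds for all $\nu$ and all such $t_k$. The integral $I_k=\int\chi_k\hat R:\nabla^2v_1$ is again a continuous function of $t_k$ alone, and
$$
|I_k-\bar I_k|=\Big|\int\hat u\,\dv\dv(\chi_k\bar R)-\int\chi_k\Q(\bar v,\hat u):\nabla^2v_1\Big|\leq C\nu^{-2}.
$$
Fix $\nu$ so that the right-hand side is at most $1$. By the intermediate value theorem we can then choose each $t_k$ so that $I_k=0$. By \eqref{e:move}, $(v_1,\hat R)\sim(v,R)$.

\textbf{Step 3. The pointwise condition.} Let $H=\nabla^2v_1$. Applying Lemma \ref{l:div} to each $\chi_k\hat R:H$ and summing, we obtain $\hat R:H=\dv V$ with $V=O_1(1)$. The condition on the eigenvalues gives $|H|^2\mathrm{Id}-H^2\geq\mathrm{Id}$, so that
$$
Y:=\tfrac12\big(|H|^2\mathrm{Id}-H^2\big)^{-1}V=O_1(1).
$$
With summation over repeated indices, put
$$
T_{ijl}=2H_{ij}Y_l-H_{il}Y_j-H_{jl}Y_i,\qquad S_{ij}=\partial_lT_{ijl}.
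$$
The complete symmetrisation of $T_{ijl}$ vanishes. Therefore $\dv\dv S=0$ and $T_{ijl}\partial_lH_{ij}=0$. Since $T_{ijl}H_{ij}=V_l$, it follows that $S:H=\dv V$. We take $R_1=\hat R-S$.
\end{proof}

A definite Hessian has no asymptotic directions. We create them in a family of thin channels and move the stress there.

Let $\mathcal A$ be the set of vectors in $\R^n$ with one or two entries equal to $1$ and all others equal to $0$. The matrices $a\otimes a$, $a\in\mathcal A$, form a basis of $\Sym$. Since $n\geq3$, there are points $p_a$ such that the closed curves $p_a+\R a$ in $\R^n/\Z^n$ are pairwise disjoint. Let $N_a(r)$ be the $r$-neighbourhood of $p_a+\R a+\Z^n$. Fix $r_0>0$ so small that all the cylinders making up the sets $N_a(7r_0)$ are disjoint.

For $\mu\geq1$ and $k\in\Z^n$ let $B_k$ be the ball of radius $r_0/\mu$ centred at $x_k=r_0k/(\sqrt n\,\mu)$. Let $\phi_k=O_{1/\mu}(1)$ be a partition of unity with $\supp\phi_k\subset B_k$. Concentric dilates of a ball $B$ are denoted by $2B$, $3B$, and so on.

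\begin{proposition}\label{p:asym}
Let $(v,R)$ be as in Proposition \ref{p:orth} and let $\mu\geq1$. Then there is a pair $(v_2,R_2)\sim(v,R)$ with $\|v_2-v\|_1\leq C$, $\nabla^2v_2=O_{1/\mu}(1)$ and
$$
R_2=\sum_{i\in I}\rho_i\,e_i\otimes e_i+R_*,\qquad R_*=O_{1/\mu}(\mu^{-1}).
$$
Here each $e_i$ is a constant unit vector, and each $\rho_i=O_{1/\mu}(1)$ is supported in a ball $B_i$ from the family $\{B_k\}$. Each ball is used at most $C(n)$ times, and
\begin{equation}\label{e:asym}
|\nabla^2v_2(e_i,e_i)|\leq C\mu^{-1}\quad\text{on }4B_i .
\end{equation}
\end{proposition}

\begin{proof}
Let $(v_1,R_1)$ be given by Proposition \ref{p:orth}, and let $H=\nabla^2v_1$.

\textbf{Step 1. Splitting the stress.} We claim that
\begin{equation}\label{e:shear}
R_1=\sum_{a\in\mathcal A}a\odot b_a,\qquad H(a,b_a)=0,\qquad b_a=O_1(1).
\end{equation}
For $X\in\Sym$ put
$$
b_a(X)=|Ha|^2Xa-(Ha\cdot Xa)Ha,\qquad P_H(X)=\sum_aa\odot b_a(X).
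$$
Then $H(a,b_a(X))=0$, hence $P_H(X):H=0$. Moreover $P_H(X):X=\sum_a|Ha\wedge Xa|^2$.

Suppose that this sum vanishes. The map $a\mapsto Ha\wedge Xa$ is quadratic, so it vanishes on all of $\R^n$. Thus $Xa=c(a)Ha$ whenever $Ha\neq0$. If $Ha$ and $Ha'$ are independent, then $c(a)=c(a+a')=c(a')$. As $H$ has rank at least two, $c$ is constant and $X\in\R H$.

Consequently the operator $X\mapsto P_H(X)+(H:X)H$ is invertible. Its inverse is a smooth function of $H$, and $H$ ranges in a fixed compact set of matrices of rank at least two. So the equation $P_H(X)+(H:X)H=R_1$ has a solution $X=O_1(1)$. Taking the inner product with $H$ shows that $H:X=0$, and \eqref{e:shear} follows.

\textbf{Step 2. Moving the stress into channels.} Choose smooth $\Z^n$-periodic functions $\Phi_a$ of mean one, supported in $N_a(r_0)$, with $\partial_a\Phi_a=0$. Let $Z_a=\nabla\Delta^{-1}(1-\Phi_a)$, computed on the torus, and $z_a(x)=\mu^{-1}Z_a(\mu x)$. Then $\dv z_a=1-\Phi_a(\mu x)$ and $\partial_az_a=0$. We have
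\begin{equation}\label{e:channel}
(1-\Phi_a(\mu x))\,a\odot b_a\ \sim\ z_a\odot\partial_ab_a-a\odot(z_a\cdot\nabla)b_a=O_{1/\mu}(\mu^{-1}),
\end{equation}
since the double divergence of either side is $\dv\big((\dv z_a)\,\partial_ab_a\big)$.

For each $a$ choose orthonormal vectors $t_a^+,t_a^-$ orthogonal to $a$. By cutting off a quadratic form in each cylinder we obtain a smooth periodic function $G$ with
$$
\nabla^2G=t_a^+\otimes t_a^+-t_a^-\otimes t_a^-\quad\text{on }N_a(6r_0),\quad a\in\mathcal A .
$$
Set $v_2=v_1+(1+\|H\|_0)\,\mu^{-2}G(\mu x)$. Then $\|v_2-v\|_1\le C$, $\nabla^2v_2=O_{1/\mu}(1)$ and $\Q(v_1,v_2-v_1)=O_{1/\mu}(\mu^{-2})$. By \eqref{e:move}, \eqref{e:shear} and \eqref{e:channel},
$$
(v,R)\sim\Big(v_2,\ \sum_{k,a}X_{k,a}+O_{1/\mu}(\mu^{-1})\Big),\qquad X_{k,a}:=\phi_k\,\Phi_a(\mu x)\,a\odot b_a .
$$

\textbf{Step 3. Asymptotic directions.} Suppose that $X_{k,a}\not\equiv0$. Then $4B_k\subset\mu^{-1}N_a(6r_0)$. Put $H_k=\nabla^2v_2(x_k)$ and $t^\pm=t_a^\pm$. We have $\pm H_k(t^\pm,t^\pm)\geq1$ and
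\begin{equation}\label{e:freeze}
\nabla^2v_2-H_k=H-H(x_k)=O_{1/\mu}(\mu^{-1})\quad\text{on }4B_k .
\end{equation}
Also $X_{k,a}:\nabla^2v_2=0$, because $H(a,b_a)=0$ and $t^\pm\perp a$. Hence $X_{k,a}:H_k=O_{1/\mu}(\mu^{-1})$.

Let $d\in\mathcal A\cup\{t^+\}$ with $H_k(d,d)\geq0$. The quadratic equation $H_k(d+st^-,d+st^-)=0$ has bounded roots $s_1\leq0\leq s_2$. A suitable convex combination of the two matrices $(d+s_jt^-)\otimes(d+s_jt^-)$ equals $d\otimes d$ plus a bounded multiple of $t^-\otimes t^-$. If $H_k(d,d)<0$, we do the same with $t^+$ in place of $t^-$, and then apply the first case to $t^+\otimes t^+$. We obtain at most $C(n)$ unit vectors $e_j$ with $H_k(e_j,e_j)=0$, and linear functionals $\lambda_j$ of norm at most $C$, such that
$$
X=\sum_j\lambda_j(X)\,e_j\otimes e_j+\frac{X:H_k}{H_k(t^-,t^-)}\;t^-\otimes t^-\qquad\text{for all }X\in\Sym .
$$
The last coefficient is identified by taking the inner product with $H_k$.

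We apply this to $X=X_{k,a}$. The last term is $O_{1/\mu}(\mu^{-1})$ and is put into $R_*$. The other terms are the $\rho_i\,e_i\otimes e_i$, and \eqref{e:asym} follows from \eqref{e:freeze}.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

The solution is the limit of a sequence of pairs $(v_q,R_q)$ with $R_q\to0$. We set
\begin{equation}\label{e:gamma}
\gamma=\min\Big\{2,\frac{n+2}3\Big\},\qquad\text{so that}\qquad\beta_n=1-\frac2{n+\gamma}.
\end{equation}
The iteration rests on the following proposition, which is proved in Section \ref{s:stage}.

\begin{proposition}[Stage]\label{p:stage}
Let $(v,R)$ be a pair with $\nabla^2v=O_1(1)$ and $R=O_1(1)$. For every $M\geq M_0(n)$ there is a pair $(v',R')\sim(v,R)$ such that, with $\ell=M^{-(n+\gamma)/2}$,
$$
\|v'-v\|_1\leq C,\qquad\nabla^2v'=O_\ell(M),\qquad R'=O_\ell(M^{-\gamma}).
$$
The constants do not depend on $M$.
\end{proposition}

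\textbf{Step 1. Formulation.} Suppose that $f\in L^p(\Omega)$ with $p>\frac1{1-\beta}$. Since $\frac n2<\frac1{1-\beta}<n$, we may assume $p<n$. The Newtonian potential of $f$ lies in $W^{2,p}_{\rm loc}\subset C^{0,2-n/p}_{\rm loc}$, and $2-n/p>\kappa(\beta)$. So $f$ has the second form in the theorem, with $F$ a multiple of the identity. After extension and approximation we may assume that $F\in C^{0,\kappa}(\R^n)$ is bounded and that $v^\flat\in C_c^\infty(\R^n)$. It then suffices to prove the $C^{1,\alpha}$ estimate.

Fix $\beta'\in(\beta,\beta_n)$ with $\kappa':=\kappa(\beta')\leq\kappa$. By \eqref{e:gamma} there is $\eta>0$ such that
\begin{equation}\label{e:eta}
1+\frac{2\eta}n<(1-\beta')\,\frac{n+\gamma}2 .
\end{equation}
Fix an integer $N\geq\max\{2,\gamma/\eta\}$, and let the mollifier $\varphi$ have vanishing moments of orders $1,\dots,N$. We say that a pair $(v,R)$ is \emph{of type} $(\Lambda,\ell)$ if
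$$
\|\nabla^{2+j}v\|_0\leq\Lambda\ell^{-j},\qquad\|\nabla^jR\|_0\leq\Lambda^n\ell^{2-j}\qquad\text{for }0\leq j\leq N .
$$
The rescaling
\begin{equation}\label{e:scale}
(v,R)\mapsto\big(\Lambda^{-1}\ell^{-2}v(\ell x),\ \Lambda^{-n}\ell^{-2}R(\ell x)\big)
\end{equation}
preserves the relation $\sim$ and turns type $(\Lambda,\ell)$ into type $(1,1)$.

\textbf{Step 2. Regularisation.} We claim that there are $\tau\in(0,1)$ and $C$ with the following property. Every pair $(v,R)$ of type $(\Lambda,\ell)$ is equivalent to a pair $(v',R')$ of type $(\frac12\tau^{\beta'-1}\Lambda,\tau\ell)$ with
\begin{equation}\label{e:increment}
\|v'-v\|_0+\ell\,\|\nabla(v'-v)\|_0\leq C\Lambda\ell^2 .
\end{equation}

By \eqref{e:scale} we may assume $\Lambda=\ell=1$. Let $M$ be large and mollify at scale $r=M^{-\eta}$. By \eqref{e:move},
$$
(v,R)\sim(v_r,R_r+\mathcal E),\qquad\mathcal E=R-R_r-\Q(v,v_r-v).
$$
The moment conditions give $\|\mathcal E\|_0\leq Cr^N\leq CM^{-\gamma}$. Moreover $\|v_r-v\|_1\leq C$ and $\|\nabla^j\mathcal E\|_0\leq C$ for $j\leq N$.

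Both $\nabla^2v_r$ and $R_r$ are $O_r(1)$, with constants depending only on $\varphi$. We rescale $(v_r,R_r)$ by \eqref{e:scale} with parameters $(r^{-2/n},r)$, apply Proposition \ref{p:stage}, and scale back. This gives $(v',R'')\sim(v_r,R_r)$ with
$$
\|v'-v_r\|_1\leq Cr^{1-2/n},\qquad\nabla^2v'=O_\tau(\Lambda_*),\qquad R''=O_\tau(M^{-\gamma}),
$$
where
$$
\tau=M^{-\eta-(n+\gamma)/2},\qquad\Lambda_*=M^{1+2\eta/n},\qquad\Lambda_*^n\tau^2=M^{-\gamma}.
$$
Since $\tau^{-1}\geq M^\gamma$, we also have $\|\nabla^j\mathcal E\|_0\leq CM^{-\gamma}\tau^{-j}$ for $0\le j\leq N$. Hence, with $R'=R''+\mathcal E$, the pair $(v',R')$ is of type $(C\Lambda_*,\tau)$, where $C$ does not depend on $M$. By \eqref{e:eta} we can fix $M$ so large that $C\Lambda_*\leq\frac12\tau^{\beta'-1}$. This proves the claim.

\textbf{Step 3. Iteration.} For $\ell_0\in(0,1]$ and $K\geq1$ define
$$
\ell_q=\tau^q\ell_0,\qquad\Lambda_q=K^{1/n}\ell_0^{-2/n}\,\tau^{q(\beta'-1)},\qquad\text{so that}\quad\Lambda_q^n\ell_q^2=K\tau^{q\kappa'} .
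$$
We construct pairs $(v_q,R_q)$ of type $(\Lambda_q,\ell_q)$ with
\begin{equation}\label{e:approx}
\det\nabla^2v_q+\dv\dv R_q=\dv\dv F_{\ell_q}.
\end{equation}
Start with $v_0=v^\flat$ and $R_0=F_{\ell_0}-\Q(0,v^\flat)$. This pair satisfies \eqref{e:approx}. It is of type $(\Lambda_0,\ell_0)$ if $K$ is large, independently of $\ell_0$.

Given $(v_q,R_q)$, let $(v',R')$ be the pair from Step 2, and put
$$
v_{q+1}=v',\qquad R_{q+1}=R'+F_{\ell_{q+1}}-F_{\ell_q}.
$$
Then \eqref{e:approx} holds for $q+1$. For $j\leq N$,
$$
\|\nabla^j(F_{\ell_{q+1}}-F_{\ell_q})\|_0\leq C[F]_\kappa\,\ell_q^\kappa\,\ell_{q+1}^{-j}\leq\tfrac12K\tau^{(q+1)\kappa'}\ell_{q+1}^{-j},
$$
provided $K\geq2C[F]_\kappa\tau^{-\kappa'}$. So $(v_{q+1},R_{q+1})$ is of type $(\Lambda_{q+1},\ell_{q+1})$. We fix $K$, which does not depend on $\ell_0$.

\textbf{Step 4. Conclusion.} We interpolate between \eqref{e:increment} and the bound $\|\nabla^2(v_{q+1}-v_q)\|_0\leq C\Lambda_q$. For $0<\theta<1$ this gives
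$$
\|v_{q+1}-v_q\|_{1+\theta}\leq C\Lambda_q\ell_q^{1-\theta}=CK^{1/n}\,\ell_0^{1-\frac2n-\theta}\,\tau^{q(\beta'-\theta)}.
$$
Taking $\theta=\beta$, we see that $v_q$ converges in $C^{1,\beta}$ to a function $v$. Since $R_q\to0$ and $F_{\ell_q}\to F$ uniformly, \eqref{e:approx} and Lemma \ref{l:det} give $\Det\nabla^2v=\dv\dv F$. Taking $\theta=\alpha<1-\frac2n$, we get $\|v-v^\flat\|_{1+\alpha}\leq CK^{1/n}\ell_0^{1-2/n-\alpha}$. This is at most $\eps$ if $\ell_0$ is small enough. \qed

\section{Proof of the Stage Proposition \ref{p:stage}}\label{s:stage}

We use the parameters
$$
\mu=M^{\gamma-1},\qquad h=M^{-n/2},\qquad\omega=M^{-\gamma/2},\qquad m=n-1 .
$$
The inequalities $1\le\gamma\leq2$ and $3\gamma\leq n+2$ give
\begin{equation}\label{e:param}
M^{-1}\leq\omega\leq\mu^{-1}\le1,\qquad\mu h\leq\omega,\qquad M\omega^2=\mu^{-1}.
\end{equation}
We take $M_0$ so large that $\sqrt n\,h\leq r_0/\mu$. Let $(v_2,R_2)$ be given by Proposition \ref{p:asym} with this $\mu$, and write $H=\nabla^2v_2=O_{1/\mu}(1)$. We must reduce the stress to size $\omega^2$.

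\textbf{Step 1. Making room for the tubes.} Besides the indices $i\in I$ of Proposition \ref{p:asym}, we introduce indices $i=(k,a)\in J:=\Z^n\times\mathcal A$, with $B_i=B_k$ and $e_i=a/|a|$. Using the partition of unity $\phi_k$, every stress that is $O_{1/\mu}(\mu^{-1})$ can be written as
\begin{equation}\label{e:J}
\sum_{i\in J}\rho_i\,e_i\otimes e_i,\qquad\rho_i=O_{1/\mu}(\mu^{-1}),\quad\supp\rho_i\subset B_i .
\end{equation}
Put $\delta_i=1$ for $i\in I$ and $\delta_i=\mu^{-1}$ for $i\in J$. In both cases, by \eqref{e:asym} or trivially,
\begin{equation}\label{e:both}
|H(e_i,e_i)|\leq\frac C{\delta_i\mu}\quad\text{on }4B_i .
\end{equation}

Join two distinct indices by an edge if $4B_i\cap4B_j\neq\emptyset$. Each index lies on at most $D=D(n)$ edges. So we can colour the edges with the numbers $1,\dots,2D$ in such a way that edges with a common end have different colours. For an edge $\{i,j\}$ of colour $r$, choose a unit vector $\zeta$ orthogonal to both $e_i$ and $e_j$, which is possible since $n\geq3$. Assign to one end of the edge the first of the two disjoint sets
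$$
\big\{x:\ 10^r\zeta\cdot x/h\in(0,\tfrac12)+\Z\big\},\qquad\big\{x:\ 10^r\zeta\cdot x/h\in(\tfrac12,1)+\Z\big\},
$$
and to the other end the second. Let $\Sigma_i$ be the intersection of all the sets assigned to $i$. Then $\Sigma_i$ is invariant under translations along $e_i$, and the sets $\Sigma_i\cap4B_i$ are pairwise disjoint.

A ball of radius $10^{-r}h$ in $e_i^\perp$ contains a ball of radius $10^{-r-1}h$ inside the set of colour $r$ assigned to $i$, if there is one. We apply this for $r=1,\dots,2D$ in turn. It follows that every ball of radius $h/2$ in $e_i^\perp$ contains a ball of radius $c_0h$ lying in $\Sigma_i$, where $c_0=10^{-2D-1}$.

In Steps 2--4 we prove the following statement.

\medskip
\noindent\emph{Claim. Let $i\in I\cup J$, and let $\rho=O_{1/\mu}(\delta_i)$ be supported in $B_i$. Then there are a number $w$ comparable to $\delta_i^{1/2}h$, a function $u$ supported in $\Sigma_i\cap4B_i$, and stresses $S,X$ supported in $4B_i$, such that}
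\begin{equation}\label{e:claim}
\begin{gathered}
\Q(v_2,u)\sim\rho\,e_i\otimes e_i+S+X,\\
u=O_w(Mw^2),\qquad S=O_{1/\mu}(\delta_i/M),\qquad X=O_w(\omega^2).
\end{gathered}
\end{equation}

\textbf{Step 2. Definition of the perturbation.} We drop the index $i$ and use orthonormal coordinates $(y,s)\in\R^m\times\R$ with $e=\partial_s$. For $k\in\Z^m$ let $y_k=hk$ and $Q_k=y_k+(-h,h)^m$. Let $\psi_k(y)=\psi(y/h-k)$ be a smooth partition of unity with $\supp\psi_k\subset Q_k$. Note that $\int\psi_k\,dy=h^m$.

By Step 1, the ball of radius $h/2$ about $y_k$ contains a ball $B_{c_0h}(z_k)$ with $B_{c_0h}(z_k)\times\R\subset\Sigma$. Fix affinely independent points $\xi_0,\dots,\xi_m\in\R^m$ and a number $c_1>0$ such that the cubes $\xi_l+(-c_1,c_1)^m$ are disjoint and lie in $B_{c_0}(0)$. Put
$$
z_{k,l}=z_k+h\xi_l,\qquad\nu=\lceil\delta^{-1/2}\rceil,\qquad w=c_1h/\nu,\qquad\bar\delta=M^nw^2=c_1^2\nu^{-2}.
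$$
Thus $\bar\delta$ is comparable to $\delta$. Divide the cube $z_{k,l}+(-c_1h,c_1h)^m$ into $\nu^m$ cubes of side $2w$, and let $\mathcal Z_{k,l}$ be the set of their centres. This set is symmetric about $z_{k,l}$.

Let $\lambda_{k,0},\dots,\lambda_{k,m}$ be the barycentric coordinates with respect to $z_{k,0},\dots,z_{k,m}$. They are uniformly bounded on $Q_k$. Therefore
$$
r_{k,l}(s):=\frac1{\bar\delta(c_1h)^m}\int\rho(y,s)\,\psi_k(y)\,\lambda_{k,l}(y)\,dy=O_{1/\mu}(1).
$$
Fix a constant $\theta>0$ with $|r_{k,l}|\leq\theta^n$. There are smooth positive functions $\sigma_\pm$ on $[-\theta^n,\theta^n]$ such that
$$
\sigma_+(r)^n-\sigma_-(r)^n=r,\qquad\sigma_+(r)^m+\sigma_-(r)^m=2\theta^m .
$$
Indeed, take $\sigma_\pm=\theta(1\pm t)^{1/m}$ and solve the first equation for $t\in(-1,1)$.

Let $\vartheta=O_{1/\mu}(1)$ be a cutoff function equal to $1$ on $2B$ and supported in $3B$. Define
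$$
A_{k,l}^\pm(s)=\vartheta(y_k,s)\,\sigma_\pm(r_{k,l}(s))=O_{1/\mu}(1).
$$
By the choice of $M_0$ we have $\vartheta(y_k,s)=1$ whenever $r_{k,l}(s)\neq0$. Hence
\begin{equation}\label{e:amp}
(A_{k,l}^+)^n-(A_{k,l}^-)^n=r_{k,l},\qquad(A_{k,l}^+)^m+(A_{k,l}^-)^m=2\theta^m\vartheta(y_k,\cdot)^m .
\end{equation}

Let $U_\pm$ be the profiles of Lemma \ref{l:profile} for $d=m$, and let $L=L(U_\pm)$. We set
\begin{equation}\label{e:u}
u(y,s)=Mw^2\sum_k\sum_{l=0}^m\sum_{z\in\mathcal Z_{k,l}}\sum_\pm A_{k,l}^\pm(s)\,U_\pm\Big(\frac{y-z}w\Big).
\end{equation}
The summands have disjoint supports, contained in $\Sigma\cap4B$, and $u=O_w(Mw^2)$. In particular $\Q(v_2,u)$ is the sum of the contributions of the individual summands.

\textbf{Step 3. The contribution of one tube.} Consider one summand
$$
u_0=Mw^2A(s)U=\bar\delta M^{-m}A(s)U,
$$
where $U$ and its derivatives are evaluated at $(y-z)/w$. For $0\leq t\leq1$ the matrix $\nabla^2(v_2+tu_0)$ has the blocks
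\begin{align*}
\mathsf B&=H_{yy}+tMA\nabla^2U=O_w(M),\\
\mathsf b&=H_{ys}+tMwA'\nabla U=O_w(M\omega),\\
\mathsf c&=H_{ss}+tMw^2A''U=O_w\big((\delta\mu)^{-1}\big).
\end{align*}
These bounds hold on $4B$ and follow from \eqref{e:param} and \eqref{e:both}. For the derivatives of $H_{ss}$ we use that $\mu^j\leq\omega w^{-j}\leq\mu^{-1}w^{-j}$ when $j\geq1$.

Every monomial in the $yy$ block of the cofactor matrix contains either $\mathsf c$ and $m-1$ entries of $\mathsf B$, or two entries of $\mathsf b$ and $m-2$ entries of $\mathsf B$. So the $yy$ block of $\Q(v_2,u_0)$ is
$$
O_w\Big(\delta M^{-m}\Big(\frac{M^{m-1}}{\delta\mu}+M^m\omega^2\Big)\Big)=O_w(\omega^2).
$$
This is where the asymptotic directions are used. The $ss$ and $ys$ blocks of the cofactor matrix are
\begin{align*}
\det\mathsf B&=(tMA)^m\det\nabla^2U+(tMA)^{m-1}\cof\nabla^2U:H_{yy}+O_w(M^{m-2}),\\
-(\cof\mathsf B)\,\mathsf b&=-(tMA)^{m-1}\cof\nabla^2U\,\big(H_{ys}+tMwA'\nabla U\big)+O_w(M^{m-1}\omega).
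\end{align*}
For a symmetric $m\times m$ matrix $Y$ write
$$
\mathcal T[Y,H]=(Y:H_{yy})\,e\otimes e-2\,e\odot(YH_{ys}).
$$
We integrate in $t$, multiply by $u_0$ and use $M^{-1}\leq\omega$. The result is
\begin{equation}\label{e:tube}
\begin{split}
\Q(v_2,u_0)={}&\frac{\bar\delta}nA^n\,U\det\nabla^2U\;e\otimes e+\frac{\bar\delta}{mM}A^m\,\mathcal T[U\cof\nabla^2U,H]\\
&-\frac{2\bar\delta w}nA^mA'\;e\odot\big(U\cof\nabla^2U\,\nabla U\big)+O_w(\omega^2).
\end{split}
\end{equation}

\textbf{Step 4. Summing the tubes in one cell.} Fix $k$. We write $g\in\mathcal G(a)$ if $g$ is smooth, compactly supported in $Q_k\times\R$, and satisfies $\|\partial_s^p\nabla_y^jg\|_0\leq C_{pj}\,a\,\mu^pw^{-j}$ for all $p,j\geq0$. We use two rules.

\begin{itemize}
\item[(a)] If $g\in\mathcal G(a)$ has values in $\R^n$ and $\int g\,dy\equiv0$, then $e\odot g\sim O_w(a\omega)$.
\item[(b)] If $g\in\mathcal G(a)$ is scalar and $\int g\lambda\,dy\equiv0$ for every affine function $\lambda(y)$, then $g\,e\otimes e\sim O_w(a\omega^2)$.
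\end{itemize}

For (a), Lemma \ref{l:div} gives $g_j=\dv_yZ_j$ with $Z_j\in\mathcal G(ah)$. With $\mathbf e_j$ the coordinate vectors, we then have $e\odot g\sim\sum_j\partial_sZ_j\odot\mathbf e_j$, and $\mu h\leq\omega$. For (b), the same lemma gives $g=\dv_y\dv_y\Theta$ with a symmetric $\Theta\in\mathcal G(ah^2)$, and $g\,e\otimes e\sim\partial_s^2\Theta$. In both cases the new stress is supported in $Q_k\times\R$ and vanishes on every $s$-interval on which $g$ does.

We now sum each of the three explicit terms in \eqref{e:tube} over the summands of \eqref{e:u} with index $k$.

The first terms add up to $g_k\,e\otimes e$ with $g_k\in\mathcal G(1)$. Recall that $U_\pm$ are even, that $E(U_\pm)=\pm n$, and that $\mathcal Z_{k,l}$ is symmetric about $z_{k,l}$. Together with \eqref{e:amp} this gives, for affine $\lambda$,
$$
\int g_k\lambda\,dy=\bar\delta(\nu w)^m\sum_lr_{k,l}\,\lambda(z_{k,l})=\int\rho\,\psi_k\lambda\,dy .
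$$
By (b), $g_k\,e\otimes e\sim\psi_k\rho\,e\otimes e+O_w(\omega^2)$.

For the second terms, define
$$
S=\frac{2n\,\theta^mc_1^m\,\bar\delta}{mM}\,\vartheta^m\,\mathcal T[L,H]=O_{1/\mu}(\delta/M).
$$
On $Q_k\times\R$ we have $H-H(y_k,\cdot)=O_h(\omega)$. So we may replace $H$ by $H(y_k,s)$ in the second terms, at the cost of an error $O_w(\omega/M)$. By \eqref{e:amp} and $L(U_\pm)=L$, the integral in $y$ of their sum is then $h^mS(y_k,s)$. Hence this sum differs from $\psi_kS(y_k,\cdot)$ by a stress $e\odot g$ with $g\in\mathcal G(1/M)$ and $\int g\,dy\equiv0$. Moreover $\psi_kS(y_k,\cdot)=\psi_kS+O_w(\omega/M)$. By (a), the sum of the second terms is equivalent to $\psi_kS+O_w(\omega^2)$.

The third terms add up to $e\odot g$ with $g\in\mathcal G(\omega)$, since $\mu w\leq\omega$. Here $\int g\,dy\equiv0$, because $2U\cof\nabla^2U\,\nabla U=\dv(U^2\cof\nabla^2U)$. By (a), this stress is equivalent to one that is $O_w(\omega^2)$.

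All these error terms are supported in $(Q_k\times\R)\cap4B$. The cubes $Q_k$ have bounded overlap and $\sum_k\psi_k=1$. Summing over $k$ proves the Claim.

\textbf{Step 5. Conclusion.} For $i\in I$ we apply the Claim to the function $\rho_i$ of Proposition \ref{p:asym} and obtain $u_i,S_i,X_i$. The balls $4B_i$ have bounded overlap and $M^{-1}\leq\mu^{-1}$, so that
$$
R_*-\sum_{i\in I}S_i=O_{1/\mu}(\mu^{-1}).
$$
We write this stress in the form \eqref{e:J} and apply the Claim to each $\rho_i$ with $i\in J$.

Let $u=\sum_{i\in I\cup J}u_i$. By Step 1 the $u_i$ have disjoint supports. Hence
$$
\Q(v_2,u)=\sum_{i\in I\cup J}\Q(v_2,u_i)\ \sim\ R_2+\sum_{i\in J}S_i+\sum_{i\in I\cup J}X_i .
$$
By \eqref{e:move}, the pair $(v,R)$ is equivalent to
$$
v'=v_2+u,\qquad R'=-\sum_{i\in J}S_i-\sum_{i\in I\cup J}X_i .
$$
For $i\in J$ we have $\delta_i/M=(\mu M)^{-1}=\omega^2=M^{-\gamma}$. All the widths satisfy $c\,\ell\leq c\,\mu^{-1/2}h\leq w\leq h\le\mu^{-1}$. Therefore \eqref{e:claim} gives
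$$
R'=O_\ell(M^{-\gamma}),\qquad\nabla^2v'=O_\ell(M),\qquad\|v'-v\|_1\leq C+CMh\leq C .
$$
This completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{BJ} E.~Baer and D.~Jerison, Optimal function spaces for continuity of the Hessian determinant as a distribution, \emph{J. Funct. Anal.} 269 (2015), 1482--1514.

\bibitem{CHI} W.~Cao, J.~Hirsch and D.~Inauen, $C^{1,1/3-}$ very weak solutions to the two dimensional Monge--Amp\`ere equation, \emph{Calc. Var. Partial Differential Equations} 64 (2025); arXiv:2310.06693.

\bibitem{CHI2} W.~Cao, J.~Hirsch and D.~Inauen, A Nash--Kuiper theorem for isometric immersions beyond Borisov's exponent, arXiv:2503.13867.

\bibitem{CHIL} W.~Cao, J.~Hirsch, D.~Inauen and M.~Lewicka, Full flexibility of the Monge--Amp\`ere system in codimension $d_*-d+1$, arXiv:2603.28909.

\bibitem{CS} W.~Cao and L.~Sz\'ekelyhidi Jr., Very weak solutions to the two-dimensional Monge--Amp\`ere equation, \emph{Sci. China Math.} 62 (2019), 1041--1056.

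\bibitem{CDS} S.~Conti, C.~De Lellis and L.~Sz\'ekelyhidi Jr., $h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings, in \emph{Nonlinear Partial Differential Equations}, Abel Symp. 7, Springer, 2012, 83--116.

\bibitem{DS} S.~Daneri and L.~Sz\'ekelyhidi Jr., Non-uniqueness and $h$-principle for H\"older-continuous weak solutions of the Euler equations, \emph{Arch. Ration. Mech. Anal.} 224 (2017), 471--514.

\bibitem{DM} S.~Dinew and S.~Myga, Very weak solutions of quadratic Hessian equations, arXiv:2409.08852.

\bibitem{GO} P.~Gladbach and H.~Olbermann, Coarea formulae and chain rules for the Jacobian determinant in fractional Sobolev spaces, \emph{J. Funct. Anal.} 278 (2020); arXiv:1903.07420.

\bibitem{Gromov} M.~Gromov, Geometric, algebraic, and analytic descendants of Nash isometric embedding theorems, \emph{Bull. Amer. Math. Soc.} 54 (2017), 173--245.

\bibitem{Isett} P.~Isett, A proof of Onsager's conjecture, \emph{Ann. of Math.} 188 (2018), 871--963.

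\bibitem{L} M.~Lewicka, The Monge--Amp\`ere system: convex integration in arbitrary dimension and codimension, arXiv:2210.04363.

\bibitem{LP} M.~Lewicka and M.~R.~Pakzad, Convex integration for the Monge--Amp\`ere equation in two dimensions, \emph{Anal. PDE} 10 (2017), 695--727.

\bibitem{Nash} J.~Nash, $C^1$ isometric imbeddings, \emph{Ann. of Math.} 60 (1954), 383--396.

\bibitem{Urbas} J.~Urbas, Regularity of generalized solutions of Monge--Amp\`ere equations, \emph{Math. Z.} 197 (1988), 365--393.

\end{thebibliography}

\end{document}
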